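\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Nonexistence of singular QC maps]{Nonexistence of singular quasiconformal maps on rigid Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every quasiconformal homeomorphism between open subsets of a rigid Carnot group is real analytic. This is the Regularity Conjecture of Kleiner, M\"uller and Xie. It follows that quasiconformally equivalent sub-Riemannian Lie groups are always quasi-isometric.
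\end{abstract}

\section{Introduction}

When are two sub-Riemannian Lie groups quasiconformally equivalent? The differentiability theorems of Pansu \cite{Pa89} and of Margulis and Mostow \cite{MM} force the tangent cones to be isomorphic. F\"assler, Koskela and Le Donne \cite{FKL} found that the large scale geometry matters too: the Heisenberg group and the roto-translation group have the same tangent cone but are not equivalent. Recently F\"assler, Le Donne, Nicolussi Golo, Ottazzi and Pansu \cite{FLNOP} showed that a quasiconformal map between geodesic Lie groups is a quasi-isometry whenever the Hausdorff dimension differs from the exponent of volume growth. They left open whether, when the two numbers agree, the groups have to be quasi-isometric; see also \cite{PT}.

This remaining case leads back to Carnot groups. A map that is not a quasi-isometry can be blown up to a quasisymmetric parametrization by a Carnot group, and one then needs to know the quasiconformal maps of that group. They are abundant on $\R^n$ and on the Heisenberg groups $\mathbb H^n$. On most other Carnot groups the contact equations are overdetermined and their smooth solutions form a finite-dimensional family. Such groups are called \emph{rigid} \cite{OW}. A quasiconformal map, however, has only first horizontal derivatives, and only almost everywhere, so the equations cannot be differentiated. The \emph{Regularity Conjecture} of Kleiner, M\"uller and Xie \cite{KMX1}, which goes back to Ottazzi and Warhurst \cite{OW}, asserts that quasiconformal maps of rigid groups are nevertheless smooth.

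The conjecture is known when all graded automorphisms are conformal \cite{Pa89,CC}, for the groups of unipotent triangular matrices \cite{KMX3}, and for products of groups that satisfy it \cite{KMX1}. On an arbitrary rigid group it is known for maps of class $C^2$ \cite{OW} or $C^1$ \cite{Le}. We prove it in general.

\begin{thm}\label{t:main}
Let $G$ be a rigid Carnot group. Then every quasiconformal homeomorphism between open subsets of $G$ is a real analytic diffeomorphism.
\end{thm}

As observed in \cite{KMX1}, the theorem combines with \cite{CO,KMX2} to give a conjecture of Xie.

\begin{cor}\label{c:xie}
Every quasiconformal homeomorphism of a rigid Carnot group onto itself is affine. On every Carnot group $G$ other than $\R^n$ and $\mathbb H^n$, a $K$-quasiconformal homeomorphism $G\to G$ is the composition of a dilation and a $C$-bi-Lipschitz map, where $C=C(G,K)$.
\end{cor}

From this we settle the case left open in \cite{FLNOP}.

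\begin{cor}\label{c:lie}
Quasiconformally equivalent geodesic Lie groups are quasi-isometric. Moreover, every quasiconformal homeomorphism between them is a quasi-isometry, unless both are quasiconformally equivalent to $\R^n$ or to $\mathbb H^n$.
\end{cor}

Section \ref{s:prelim} collects the definitions and the results that we quote. Theorem \ref{t:main} and Corollary \ref{c:xie} are proved in Section \ref{s:proof}, which opens with an outline of the argument. Section \ref{s:ex} shows by examples that the assumptions are needed. Corollary \ref{c:lie} is proved in Section \ref{s:app}.

\section{Preliminaries}\label{s:prelim}

Let $G$ be a Carnot group with Lie algebra $\g=V_1\oplus\dots\oplus V_s$ and homogeneous dimension $Q$. We put $V=V_1$ and fix a basis $X_1,\dots,X_\ell$ of $V$. We identify $G$ with $\g$ by the exponential map. We write $x_1$ for the first layer of $x$, $\|x\|=d(0,x)$, $B_R=B(0,R)$, $\delta_t$ for the dilations and $\tau_x$ for the left translations. Bars $|\cdot|$ denote Euclidean norms. The group $\Aut(G)$ of graded automorphisms is regarded as a subgroup of $GL(V)$. A map $\tau_x\circ A$ with $A\in\Aut(G)$ is \emph{affine}.

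Elements of $\g$ act as left-invariant vector fields. They generate the complex enveloping algebra $\mathcal U$, a graded Noetherian domain, whose graded dual is the space of polynomials on $G$.

\begin{defn}
A homeomorphism $f$ between open subsets of $G$ is \emph{$K$-quasiconformal} if, at every point $x$,
\[
\limsup_{r\to0}\frac{\sup_{d(x,y)\le r}d(f(x),f(y))}{\inf_{d(x,y)\ge r}d(f(x),f(y))}\le K.
\]
A quasiconformal homeomorphism $G\to G$ will be called a \emph{global map}.
\end{defn}

We use the following facts freely \cite{Pa89,HK,HKST,KMX1}. Quasiconformal maps are locally quasisymmetric, and global maps are quasisymmetric. Inverses and compositions are quasiconformal. The map $f$ lies in the horizontal Sobolev space $W^{1,Q}_{loc}$ and has a Pansu differential $Df(x)\in\Aut(G)$ almost everywhere. With $J_f=|\det_{\g}Df|$ one has $|Df|^Q\lesssim J_f$, the chain rule and the change of variables formula. Normalized $K$-quasiconformal maps are equicontinuous, and under locally uniform convergence the horizontal differentials converge weakly. Two global maps with the same differential differ by a left translation.

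\begin{defn}
A vector field is \emph{contact} if its flow preserves the horizontal bundle. The group $G$ is \emph{rigid} if the space $\p$ of contact vector fields is finite-dimensional. A point is \emph{regular} for $f$ if $f$ is a real analytic diffeomorphism near it. The other points form the \emph{singular set} $\Sigma(f)$.
\end{defn}

\begin{thm}[{\cite{OW,DR,CO}}]\label{t:rigid}
The group $G$ is rigid if and only if $\ad X$ has rank at least two on $\g_\C$ for every nonzero $X\in V_\C$. In that case $\p$ is a graded Lie algebra of polynomial fields, its negative part consists of the right-invariant fields, and every contact field on a connected open set extends to an element of $\p$. Moreover, a global map without singular points is affine.
\end{thm}

The criterion shows that $\dim[\g,\g]\ge3$ if $G$ is rigid. By mollification, distributional contact fields also belong to $\p$. We write $e^v$ for the time-one flow of a small $v\in\p$.

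\begin{thm}[{\cite[Theorem 1.1 and Section 4.1]{LDX}}]\label{t:ldx}
Let $F$ be a global map such that $DF$ preserves a subspace $0\ne W\subsetneq V$ almost everywhere. Then $F$ permutes the left cosets of the subgroup generated by $W$, and, up to a dilation, $F$ is bi-Lipschitz with a constant depending only on $G$, $W$ and $K$.
\end{thm}

\begin{thm}[{\cite{KMX1,KMX2}}]\label{t:kmx}
\textup{(i)} Let $G$ be nonrigid and different from $\R^n$ and $\mathbb H^n$. Then either all global maps are affine, or there is a subspace $0\neq W\subsetneq V$ such that $DF(x)W$ is almost everywhere constant for each global map $F$.

\textup{(ii)} If a global map $F$ is the identity outside a compact set, then the operator $\int_G(DF(x)^*-I)\,dx$ vanishes on the cohomology $H^*(\g)$.
\end{thm}

Part (ii) follows from the approximation theorem of \cite{KMX1}. The mollifications $F_\rho$ constructed there are the identity outside a compact set. For closed left-invariant forms $\omega,\eta$ of complementary degrees and weights they satisfy $F_\rho^*\omega\wedge\eta\to DF^*\omega\wedge\eta$ in $L^1_{loc}$. One concludes by Stokes' theorem and Poincar\'e duality.

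Next we linearize the contact equation. Let $X(y)\in\g$ be the value at $y$ of the field $X\in V$ in exponential coordinates. A quasiconformal map $h=\id+u$ satisfies $Xh=(Dh\,X)(h)$ and $\nabla u_1=Dh-I$, where $\nabla$ is the horizontal gradient. Taylor expansion in $u$ gives, for bounded $x$ and $u$,
\begin{equation}\label{e:lin}
\mathcal Du=b(x,u)\nabla u_1+O(|u|^2),\qquad |\nabla u|\lesssim|\nabla u_1|+|u|.
\end{equation}
Here $b$ is polynomial, $b(x,0)=0$, and $\mathcal Du$ lists the nonhorizontal parts of the brackets $[X_i,u]$, with $u$ viewed as a vector field. Thus $\ker\mathcal D=\p$.

\begin{lem}\label{l:korn}
If $G$ is rigid and $\psi\in C_c^\infty(B_1,\g^*)$ annihilates $\p$, then $\psi=\mathcal D^*\Psi$ with $\Psi$ smooth and compactly supported in $B_1$.
\end{lem}

\begin{proof}
In a left-invariant frame $\mathcal D$ is a homogeneous matrix over $\mathcal U$. The module that it presents is dual to $\p$, hence finite-dimensional. So the range of $\mathcal D^*$ contains $\fr m^MC_c^\infty(B_1,\g^*)$ for some $M$, where $\fr m$ is the augmentation ideal. A test function of integral zero is a divergence, so $\fr mC_c^\infty(B_1)$ has codimension one. Iterating and counting dimensions, we see that $C_c^\infty(B_1)/\fr m^MC_c^\infty(B_1)$ is dual to the polynomials of weighted degree less than $M$. Every linear functional that vanishes on the range of $\mathcal D^*$ is therefore given by a polynomial field, which must lie in $\p$.
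\end{proof}

\section{Proof of the regularity theorem and a first consequence}\label{s:proof}

The proof is by induction on the dimension. Throughout this section $G$ is rigid, and Theorem \ref{t:main} is assumed for rigid groups of smaller dimension.

The plan is as follows. We first show that a map is regular where its distortion is almost maximal, so that singular sets are nowhere dense. We then use the induction hypothesis to treat maps whose differentials preserve a subspace. If a singular point still exists, repeated commutators turn it into a nontrivial quasiconformal map with compact support. Such a map allows one to cut off solutions of certain overdetermined linear systems, and this forces $\g$ to be defined by essentially one irreducible module of relations. The Lie algebras of this kind can be listed. Each of them is excluded by a nonnegative function of $DF$ whose mean is prescribed by Theorem \ref{t:kmx}(ii).

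Several classical devices enter: Campanato's iteration, Mautner's argument, the use of commutators to shrink supports, Fox derivatives and Chen's iterated integrals. That weak convergence improves to strong convergence at extreme points is a standard principle in the calculus of variations. Extreme linear parts of quasi-isometries of nilpotent groups are used in \cite{Bu}.

\subsection{Regular points}
In this subsection $f$ is $K$-quasiconformal, and implicit constants depend on $G$ and $K$. For $B=B(x,r)$ put $\sigma_B=\tau_x\delta_r$. A \emph{sub-ball} of $B$ is a ball $B(x',r')$ with $d(x,x')+r'\le r$. We say that $f$ is \emph{$\varepsilon$-flat} on $B$ if $|A^{-1}f\sigma_B-\id|\le\varepsilon$ on $B_{10}$ for some affine map $A$.

Fix a nonzero $\varphi_0\ge0$ in $C_c^\infty(B_1)$, and let $\Pi$ be the orthogonal projection onto $\p$ in $L^2(\varphi_0\,dx)$. For small $\varepsilon$ the implicit function theorem gives a unique small $v\in\p$ such that
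\[
h_B:=e^{-v}A^{-1}f\sigma_B=\id+u_B\quad\text{satisfies}\quad\Pi u_B=0.
\]
The map $h_B$ does not depend on $A$. Put
\[
a(B)=\|u_B\|_{L^2(B_1)},\qquad e(B)=a(B)+\|Dh_B-I\|_{L^2(B_1)}.
\]
Since $\Pi u_B=0$, Lemma \ref{l:korn} and \eqref{e:lin} give
\begin{equation}\label{e:korn}
\Big|\int \psi\cdot u_B\Big|\le C_\psi\, a(B)e(B)\qquad\text{for every }\psi\in C_c^\infty(B_1,\g^*).
\end{equation}
To compare scales, let $B'=\sigma_B(B(y,t))$ be a sub-ball of $B$. Suppose that $f$ is $\varepsilon$-flat on both, with $\varepsilon$ small in terms of $t$. Put $\sigma=\tau_y\delta_t$ and $\tilde u=\sigma^{-1}h_B\sigma-\id$. Then
\begin{equation}\label{e:scale}
\tilde u=\sigma^*u_B+O_t(|u_B\circ\sigma|^2),\qquad|u_B\circ\sigma|\lesssim t|\tilde u|,
\end{equation}
and hence, by \eqref{e:korn},
\begin{equation}\label{e:drift}
\id+\tilde u=e^vh_{B'},\qquad |v|\lesssim|\Pi\tilde u|\le C_{y,t}\,a(B)e(B).
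\end{equation}

\begin{prop}\label{p:flat}
There is $\varepsilon>0$ with the following property. If $f$ is $\varepsilon$-flat on all sub-balls of a ball, then the centre of that ball is regular.
\end{prop}

\begin{proof}
Let $m(B)$ be the supremum of $\|u_{B'}\|_{L^\infty(B_1)}$ over the sub-balls $B'$ of $B$. We claim that, given $\eta>0$, for small $\varepsilon$ one has $\|u_{B/4}\|_{L^\infty(B_1)}\le\eta\,m(B)$.

Otherwise take counterexamples $u^i=u_{B^i}$ with $\varepsilon_i\to0$, and put $m_i=m(B^i)$. For $y\in B_{1/2}$ and $t=2^{-k}$ let $v_k$ be the field in \eqref{e:drift}. For fixed $k$ and large $i$ we have $\tilde u=v_k+O(m_i)$, and so $v_{k+1}=\delta_{1/2}^*v_k+O(m_i)$. The part of $v_k$ of nonnegative degree is therefore $O(km_i)$. By \eqref{e:scale}, on $B(y,2^{-k})$ the field $u^i$ differs by $O(k2^{-k}m_i)$ from a right-invariant field, whose size must be $O(m_i)$. Thus $u^i/m_i$ oscillates by $O(k2^{-k})$ on this ball, and a subsequence converges uniformly on $B_{1/2}$. Since $\nabla u^i_1\to0$ weakly in $L^2$, the limit lies in $\p$ by \eqref{e:lin}. Hence $u_{B^i/4}=o(m_i)$, which proves the claim.

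It follows that $m(B/8)\le\eta\,m(B)$. So $m(B)\le Cr^M$ for balls of radius $r$, with $M$ as large as we wish. Let $P_B=f\sigma_Bh_B^{-1}\sigma_B^{-1}$, an analytic contact diffeomorphism. If $B'$ is a sub-ball of half the radius, then \eqref{e:drift} gives $P_{B'}=P_Be^w$ with $|w|\le Cr^{M-c}$, where $c$ is the top degree in $\p$. Near the centre we can thus write $P_{B(x,r)}=Pe^{w(x,r)}$ with $P$ fixed. The limits $w(x)=\lim_{r\to0}w(x,r)$ exist and satisfy $|w(x)-w(x')|\le Cd(x,x')^{M-c}$. For $M>c+1$ the function $w$ is constant, and $f=Pe^w$.
\end{proof}

\begin{prop}\label{p:dense}
Let $K_0$ be the essential supremum of $|Df|^Q/J_f$, with the Hilbert--Schmidt norm on $\mathrm{End}(V)$. There is $\gamma>0$ such that almost every point where $(1+\gamma)|Df|^Q\ge K_0J_f$ is regular. In particular, $\Sigma(f)$ is nowhere dense.
\end{prop}

\begin{proof}
We choose small constants $\theta,\eta,\varepsilon,\gamma$ in this order. Take a point as in the statement that is a point of differentiability and an $L^2$ Lebesgue point of $Df$. We blow up and compose with the inverse of the differential $A$ at that point. Then $f$ is as close to the identity as we wish on $B_{100}$, uniformly and in $W^{1,2}$. Replace the norm of $g\in\mathrm{End}(V)$ by $|Ag|/|A|$. Then $|Df|^2\le(1+\gamma)J_f^{2/Q}$, and concavity gives, with $c=2(1+\gamma)/Q$,
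\begin{equation}\label{e:convex}
|Df-I|^2\le\gamma+c\,(J_f-1)-2\langle I,Df-I\rangle.
\end{equation}
By Proposition \ref{p:flat} it is enough to show that $f$ is $\varepsilon$-flat on all sub-balls of $B_1$. After a translation we need only consider those centred at $0$.

For $0<\kappa\le1$ let $\mathcal F_\kappa$ consist of the balls $B(x,r)$ with $\|x\|+\kappa\le\sqrt r\le1$. Assume that
\begin{equation}\label{e:H}
f\text{ is $\varepsilon$-flat on $B$ and }e(B)\le\varepsilon\quad\text{for all }B\in\mathcal F_\kappa.
\end{equation}
This holds for $\kappa=1$, and we shall deduce it for $\kappa/2$. Let $E$ be the larger of $\sqrt\gamma$ and $\sup_{\mathcal F_\kappa}e$. On balls of radius at least $1/100$ all the quantities below are $O(\gamma)$, by our normalization.

\emph{Step 1: $a(B)\le\eta E$ on $\mathcal F_\kappa$.} By compactness of the Sobolev embedding, for each $\eta'>0$ there are finitely many test functions $\psi_i$ with
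\[
\|u\|_{L^2(B_{1/2})}\le\eta'\big(\|u\|_{L^2(B_1)}+\|\nabla u\|_{L^2(B_1)}\big)+\sum_i\Big|\int\psi_i\cdot u\Big|.
\]
Apply this to $u_{2B}$ and use \eqref{e:lin} and \eqref{e:korn}.

\emph{Step 2: $a(B)\lesssim_\theta\eta E\,w(B)$, where $w(B)=\sqrt r+(\|x\|+\kappa)/\sqrt r$.} Cover $B$ by $O(\theta^{-Q})$ balls $B'$ of radius $\theta r$ centred in $B$. Then $w(B')\le2\theta^{-1/2}w(B)$ and $w(2B)\le2w(B)$. If $w(B)\le\sqrt\theta/2$, all these balls lie in $\mathcal F_\kappa$, and \eqref{e:scale} and \eqref{e:drift}, applied in $2B$, give
\[
a(B)\le C\theta\max_{B'}a(B')+C_\theta\,\varepsilon\,a(2B).
\]
For such $B$ the ratio $a/w$ is thus at most $C\sqrt\theta+C_\theta\varepsilon\le\frac12$ times its supremum, which is finite. For the other balls use Step 1. From now on $\theta$ is fixed.

\emph{Step 3.} For $B\in\mathcal F_\kappa$ we can write $f\sigma_B=\tau\delta_re^{v}h_B$, where $\tau$ is a left translation, $v\in\p$ has only components of nonnegative degree, and
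\[
|v|\lesssim\gamma+\eta E^2.
\]
Indeed, descend to $B$ through the concentric balls $2^kB$, starting at a radius in $(\frac12,1]$. At each step $\delta_{1/2}^*$ does not increase $|v|$, and \eqref{e:drift} adds $O(ae)=O(\eta E^2w)$. The sum of $w$ over these balls is bounded.

\emph{Step 4.} Put $F=e^vh_B=\id+u$. Let $\varphi\ge0$ be a test function supported in $B_{9/10}$ and equal to $1$ on $B_{3/5}$. The map $F$ satisfies \eqref{e:convex}; multiply by $\varphi\circ F$ and integrate. We have
\begin{align*}
\int(J_F-1)\,\varphi\circ F&=\int(\varphi-\varphi\circ F)=-\int d\varphi(u)+O(\|u\|_2^2),\\
\int\langle I,\nabla u_1\rangle\,\varphi\circ F&=-\int\langle I,u_1\otimes\nabla\varphi\rangle+O(\|u\|_2\|\nabla u_1\|_2).
\end{align*}
By \eqref{e:korn} and Steps 1 and 3, both are $O(\gamma+\eta E^2)$. Hence $e(B/2)^2\lesssim\gamma+\eta E^2$. This gives $E^2\lesssim\gamma+\eta E^2$, that is, $E\lesssim\sqrt\gamma$.

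So the maps $F$ are $O(\sqrt\gamma)$-close to the identity in $W^{1,2}(B_1)$. By equicontinuity they are uniformly close to it on $B_{1/2}$ when $\gamma$ is small. If $B\in\mathcal F_{\kappa/2}$ has radius at most $1/100$, then $100B\in\mathcal F_\kappa$. Hence \eqref{e:H} holds for $\kappa/2$.

The last assertion follows by restricting $f$ to arbitrary open sets.
\end{proof}

\subsection{Maps that preserve a subspace}
The induction hypothesis and Theorems \ref{t:rigid} and \ref{t:kmx}(i) give the following.

\begin{lem}\label{l:ind}
Let $G'$ be a Carnot group with $\dim G'<\dim G$ and $\dim[\g',\g']\ge2$. Then either all global maps of $G'$ are affine, or its first layer has a proper nonzero subspace $W$ such that $DF\,W$ is constant for each global map $F$.
\end{lem}

\begin{prop}\label{p:red}
Let $0\ne W_0\subsetneq V$. A global map of $G$ whose differential preserves $W_0$ is affine. A quasiconformal map on an open subset of $G$ whose differential preserves $W_0$ has no singular points.
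\end{prop}

\begin{proof}
By Proposition \ref{p:flat}, near a singular point there are arbitrarily small balls on which the map is not $\varepsilon$-flat. Rescaling them produces a nonaffine global map, whose differential still preserves $W_0$. So it suffices to prove the first assertion.

Consider all counterexamples $F$, for all $W_0$. They are bi-Lipschitz by Theorem \ref{t:ldx}. We normalize them so that $F(0)=0$ and $I$ is an essential value of $g=DF$. Let $W''$ be the span of the subspaces $(g-I)V$, over the essential values of $g$, and choose $F$ with $\dim W''$ minimal. Let $W'$ be a maximal proper subspace of $W''$ invariant under $g$; if $W''=V$ we take $W'\supset W_0$. By minimality,
\begin{equation}\label{e:min}
\text{every global map $F'$ with $(DF'-I)V\subset W'$ is affine.}
\end{equation}

\emph{Step 1. Let $W\subset V$ satisfy $(g-I)W\subset W'$, and let $\fr j$ be the ideal generated by $W$. Then $F(xz)=F(x)z$ for $z\in\fr j$. In particular $g=I$ on $\fr j$, and $[W'',\fr j]=0$.}

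If $\psi$ is a Lipschitz function on $G$, then $\{X\in\g:X\psi=0\}$ is an ideal. Indeed, for such $X$ and for $Y\in V$ we have $X^kY\psi=(\ad_X^kY)\psi=0$ for large $k$. The bounded function $Y\psi$ is thus constant along $X$, so $[X,Y]\psi=0$.

Apply this to $F_1-x_1$ modulo $W'$. We find $(g(zx)-g(x))V\subset W'$ for $z\in\fr j$. By \eqref{e:min} the map $F\tau_zF^{-1}$ is affine. Its displacement is sublinear, so it is a left translation. Thus $F(zx)=\phi(z)F(x)$ for a homomorphism $\phi$. The homomorphisms
\[
z\mapsto F(x)^{-1}F(xz)=\Ad_{F(x)}^{-1}\,\phi\,\Ad_x z
\]
are Lipschitz, hence graded. As $\Ad$ acts trivially on the associated graded algebra, they all equal $\phi$. So $g=\phi$ on $\fr j$, and $\phi=I$ by the normalization. Finally, $[gY,z]=g[Y,z]=[Y,z]$ for $Y\in V$ and $z\in\fr j$.

\emph{Step 2. Let $\fr h$ be the subalgebra generated by $W''$. Then $\fr z=[\fr h,\fr h]$ has dimension at most one.}

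Apply Step 1 to $W'$, and call $\fr i$ the ideal that it generates. Then $\fr q=\fr h/W'$ is a Carnot algebra with first layer $W''/W'$, of smaller dimension than $\g$. The maps $h\mapsto F(x)^{-1}F(xh)$ descend to global maps $F^x$ of its group. For almost every $x$ the differential of $F^x$ is induced by $g$. Along a sequence $t\to\infty$ for which $\delta_t^{-1}F\delta_t$ converges, all the maps $\delta_t^{-1}F^x\delta_t$ have the same limit.

Suppose that $\dim\fr z\ge2$ and apply Lemma \ref{l:ind}. In the first alternative the linear parts of the $F^x$ coincide, so $g=I$ on $W''/W'$. Then $W''/W'$ is a line, and $\fr z=0$. In the second alternative the subspaces $DF^xW$ coincide, so $W$ is invariant under $g$. This contradicts the maximality of $W'$.

\emph{Step 3. We have $(g-I)W''\subset W'$.}

Let $\vartheta\in V_2^*$ vanish on $(\fr i+\fr z)\cap V_2$. The form $\omega=\vartheta([\cdot,\cdot])$ vanishes on $W''\times W''$. So $\omega=\sum p_i\wedge q_i$, where $p_i\in V^*$ and the $q_i$ form a basis of the annihilator of $W''$. There is a polynomial $\zeta$ on $G$ with horizontal differential $\sum p_i\,dq_i$. Since $q_i\circ g=q_i$,
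\[
Y(\zeta\circ F)=\sum_iq_i(Y)\,p_i(F_1)\qquad\text{for }Y\in V.
\]
For $X\in W''$ this gives $X(\zeta\circ F)=0$, and hence $X^kY(\zeta\circ F)=0$ for large $k$. So the Lipschitz function $p_i(F_1)$ is affine on each line $x\exp(\R X)$. Two such lines diverge sublinearly, so the slopes agree, and $p_i(gX)=p_i(X)$. This shows that $(g-I)W''$ lies in
\[
W^\flat=\{X\in W'':[X,V]\subset\fr i+\fr z\}.
\]
This subspace is invariant and contains $W'$. If $W^\flat=W'$ we are done.

Otherwise $W^\flat=W''$. As $W''$ commutes with $\fr i+\fr z$, the Jacobi identity shows that $\fr z$ is central. For $X\in W''$ and $Y\in V$ we have
\[
[X,Y]\equiv g[X,Y]=[gX,gY]\equiv[gX,Y]\pmod{\fr z}.
\]
So $\ad(gX-X)$ takes values in $\fr z$, and $gX=X$ by Theorem \ref{t:rigid}.

\emph{Step 4.} Step 1 now applies to $W''$. The ideal $\fr a$ generated by $W''$ is therefore abelian. Since $g\equiv I$ modulo $\fr a$, we can write $F(x)=x\exp(v(x))$ with $v\colon G\to\fr a$. Then $gX=X+Xv+[X,v]$ for $X\in V$. This says that $v$, read in a left-invariant frame, is a contact field. Hence $g$ is a bounded polynomial, and $F$ is affine.
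\end{proof}

\subsection{From a singular point to compact support}

\begin{lem}\label{l:sep}
Suppose that some quasiconformal map on an open subset of $G$ has a singular point. Then $\Aut(G)$ is irreducible on $V$. Moreover, for each $q\ne0$ there is a global map whose regular set has a component $\Omega$ with $q\in\Omega$ and $0\in\partial\Omega$.
\end{lem}

\begin{proof}
Irreducibility follows from Proposition \ref{p:red}. As in its proof there is a nonaffine global map, and this has singular points by Theorem \ref{t:rigid}.

Let $H$ be the set of $q$ such that $F_1(xq)=F_1(x)$ for all global maps $F$ and all $x$. It is a closed dilation-invariant subgroup of $[G,G]$, so it has a graded Lie algebra $\fr h$. Global maps permute its left cosets. We claim that $H=\{0\}$.

Suppose not, and let $\fr z$ be the highest nonzero layer of $\fr h$. Fix $q_0\notin H$ that normalizes $H$, a global map $F$ and a coset $xH$. Distinct cosets of $H$ are at positive distance \cite[Section 4.1]{LDX}. Let $c$ be the distance from $xH$ to $F^{-1}(F(x)q_0H)$. Quasisymmetry, with distortion function $\eta$, gives
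\[
d(F(y),F(y'))\le\|q_0\|\,\eta(d(y,y')/c)\qquad\text{for }y\in xH,\ y'\in G.
\]
Let $z\in\fr z$ and $Y\in V$, and let $k$ be maximal with $\ad_z^kY\ne0$. If $k\ge1$, take $y=x\exp(tz)$ and $y'=y\exp(t^{-k}Y)$, and let $t\to\infty$. Since $F_1(y')=F_1(x\exp(t^{-k}\Ad_{\exp tz}Y))$, we get $\ad_z^kY\in\fr h$, which is impossible. So $\fr z$ is central.

Let $F$ be nonaffine with $F(0)=0$. Its differential is invariant under $\fr z$, so $F(zx)=\phi(z)F(x)$ for an injective linear map $\phi\colon\fr z\to\fr h$. As $\fr z$ is the highest layer, $\|F(\delta_tz)\|\gtrsim t$ for large $t$ and $z\neq0$. The same holds for $F^{-1}$, so quasisymmetry gives $\|F(\delta_tz)\|\lesssim t$. Hence $\phi(\fr z)=\fr z$, and $\phi=DF|_{\fr z}$. After composition with an automorphism, $\phi=I$. Then $F$ descends to a global map of the quotient of $G$ by a line in $\fr z$, with the same horizontal differential. Since $\dim[\g,\g]\ge3$, Lemma \ref{l:ind} and Proposition \ref{p:red} show that $F$ is affine. This contradiction proves the claim.

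Now let $H'$ be the set of $q$ such that $\Sigma(F)q\subset\Sigma(F)$ for all global $F$. It is a closed semigroup invariant under $\Aut(G)$. With $q$ it contains $q_1=\lim\delta_{1/n}(q^n)$ and $-q_1$. If $q_1\ne0$, irreducibility gives $H'=G$, contrary to Proposition \ref{p:dense}. So $H'\subset[G,G]$. Let $q\in H'$ and let $F$ be regular at $x$ and $xq$. Applying the definition of $H'$ to the maps $F'\circ F$, we see that $F(x)^{-1}F(xq)\in H'$. Such $x$ are dense, so $H'\subset H=\{0\}$.

Thus for $q\ne0$ some global map is singular at $0$ and regular at $q$. Let $x=q\,\delta_t(q^{-1})$ be the first singular point as $t$ runs from $0$ to $1$. Then $q=x\,\delta_tq$, and it remains to precompose with $\tau_x\delta_t$.
\end{proof}

\begin{prop}\label{p:compact}
Under the hypothesis of Lemma \ref{l:sep}, some global map other than the identity has compact support.
\end{prop}

\begin{proof}
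Let $F$ and $\Omega$ be as in Lemma \ref{l:sep}. On $\Omega$, the map $F$ pushes the right-invariant field of $X\in\g$ to some $v_X\in\p$. The quasiconformal maps
\[
b_X=\tau_{\exp X}^{-1}F^{-1}e^{v_X}F
\]
are defined on any given ball for small $X$, and tend to the identity as $X\to0$. For small $X$ they equal the identity on any given compact subset of $\Omega$. There are arbitrarily small $X$ with $b_X(0)\ne0$. Otherwise $F(\exp X)=e^{v_X}(F(0))$ near $0$, so $F$ would be an injective orbit map of an analytic local action, hence regular at $0$.

Cover the unit sphere by compact sets $D_1,\dots,D_N$, each contained in some such $\Omega$. We prove the following by induction on $i$.
\begin{quote}
There is a neighbourhood of $D_1\cup\dots\cup D_i$ such that, for all $R,\varepsilon>0$, some quasiconformal embedding $a\colon B_R\to G$ fixes that neighbourhood pointwise, moves points by less than $\varepsilon$, and is the identity on a nonempty open subset of $B_\varepsilon$ but not on all of $B_\varepsilon$.
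\end{quote}
For a single set $D_i$ the maps $b_X$ have these properties. Let $a$ be given for $i-1$. Let $b$ be given for $D_i$, with displacement so small that it is negligible compared with the open set in $B_\varepsilon$ fixed by $a$. For $z\in B_{3\varepsilon}$ put $b^z=\tau_zb\tau_z^{-1}$ and $c_z=a^{-1}(b^z)^{-1}ab^z$. When $\varepsilon$ is small, $c_z$ is the identity on a fixed neighbourhood of $D_1\cup\dots\cup D_i$ and on an open subset of $B_\varepsilon$. It moves points by less than $4\varepsilon$. We only have to find $z$ with $c_z\neq\id$ on $B_\varepsilon$.

Suppose there is none. For $x\in B_\varepsilon$, the map $b^z$ then fixes $x$ if and only if it fixes $a(x)$. Let $\chi$ be the indicator function of the fixed set of $b$, and put $q_x=x^{-1}a(x)$. We obtain
\[
\chi(yq_x)=\chi(y)\qquad\text{for }x\in B_\varepsilon,\ y\in B_{2\varepsilon}.
\]
Differentiate with respect to $x$ along $X\in V$. For almost every $x$, the left-invariant field $Da(x)X-\Ad_{q_x}^{-1}X$ annihilates the distribution $\chi$ on $B_\varepsilon$. As $\chi$ is not constant there, the fields that annihilate it form a proper subalgebra of $\g$. Its projection to $V$ lies in a hyperplane, and this hyperplane contains $(Da-I)V$. By Proposition \ref{p:red} the map $a$ is analytic on $B_\varepsilon$, which is absurd.

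For $i=N$, restrict $a$ to $B_1$ and extend it by the identity.
\end{proof}

\subsection{Consequences of compact support}
It remains to prove the following.

\begin{prop}\label{p:none}
If $G$ is rigid and $\Aut(G)$ is irreducible on $V$, then the identity is the only global map with compact support.
\end{prop}

Until the end of its proof we assume, to the contrary, that the group $\mathcal Q$ of compactly supported global maps is nontrivial. Let $\Lambda\subset\Aut(G)$ be generated by the dilations and by the essential values of $DF$ for $F\in\mathcal Q$. Let $L$ be its Zariski closure in $GL(V_\C)$.

A compactly supported distribution $u$ on $G$ agrees on polynomials with a unique formal series $\sum_k\hat u_k$, with $\hat u_k\in\mathcal U$ of weight $k$, applied to the Dirac mass at $0$. The map $u\mapsto\hat u$ is injective, and $\widehat{Pu}=P\hat u$ for $P\in\mathcal U$. In particular $Pu=0$ implies $P=0$ or $u=0$. For $\xi\in V_\C^*$ define $P(\xi)$ by $Pe^{\xi(x_1)}=P(\xi)e^{\xi(x_1)}$. Then
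\begin{equation}\label{e:fourier}
\int e^{-\xi(x_1)}u=\sum_k\hat u_k(\xi).
\end{equation}

\begin{lem}\label{l:L}
\textup{(i)} The group $L$ is irreducible on $V_\C$, hence reductive.

\textup{(ii)} If a matrix coefficient $\phi$ of the weight $w$ part of $H^k(\g)$ is nonnegative on $\Lambda$, then $\phi=c\,|\det_V|^{w/\ell}$ on $\Lambda$. So $\phi^{2\ell}=c^{2\ell}\det_V^{2w}$ on $L$.

\textup{(iii)} The group $\Lambda$ is not conformal for any inner product on $V$.

\textup{(iv)} For each $\xi\in V_\C^*\setminus\{0\}$ there are maps $F_m\in\mathcal Q$, supported in a fixed ball and tending to the identity, that agree on a fixed ball around $0$ with left translations $\tau_{y_m}$ satisfying $\xi((y_m)_1)\ne0$.
\end{lem}

\begin{proof}
(i) As $\Lambda$ is normal in $\Aut(G)$, the module $V_\C$ is semisimple. Let $W\ne0$ be a submodule and $F\in\mathcal Q$. The compactly supported function $F_1-x_1$ modulo $W$ is annihilated by $W$, so it vanishes. If $V_\C$ were a nontrivial direct sum, we would get $F_1=x_1$ and $F=\id$.

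(ii) Let $\nu$ be the distribution of $DF$ on a ball containing the support of $F\in\mathcal Q$. By Theorem \ref{t:kmx}(ii), $\phi=\int\phi(\,\cdot\,g)\,d\nu(g)$. The nonnegative coefficients form a closed pointed cone invariant under right translations. If $\phi$ spans an extreme ray, then $\phi(\,\cdot\,g)$ is proportional to $\phi$ for all $g$ in the support of $\nu$. So $\phi$ is a multiple of a positive character $\chi$ of $\Lambda$, which extends to $L$. The character $\chi^\ell/\det^w$ is trivial on the scalars, which form the centre of $L$. It therefore has finite order. This proves (ii) on the extreme rays, and hence in general.

(iii) Otherwise $DF=tO$ with $t>0$ and $O$ orthogonal. The means of $DF$ and of $t^Q$ are $I$ and $1$. Jensen's inequality gives $t=1$, and then $O=I$.

(iv) By (ii), $J_F=|\det_VDF|^{Q/\ell}$. So $|DF|^Q/J_F$ is minimal exactly at conformal matrices. By (iii) and Proposition \ref{p:dense}, some $F\in\mathcal Q$ has a regular point with differential $A\ne I$.

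Consider the group of global maps that fix $0$, are regular at $0$, and agree with a left translation outside a compact set. It is normalized by dilations, and one of its elements has a germ $\varphi$ at $0$ with differential $A$. The germs $\delta_t^{-1}\varphi\delta_t$ depend smoothly on $t\in[0,1]$, with value $A$ at $t=0$. They have the form $p_t\varphi$, where $p_t$ is a path in the simply connected nilpotent group of the positive part of $\p$. The $p_t$ with $t>0$ generate an arcwise connected subgroup. By Yamabe's theorem it is a connected Lie subgroup, hence closed, so it contains $p_0$. Our group therefore contains a map $F$ with germ $A$ at $0$.

Let $F=\tau_z$ near infinity. As $y\to0$, the maps $\tau_{zyz^{-1}}^{-1}F\tau_yF^{-1}$ are supported in a fixed ball and tend to the identity. Near $0$ they are translations with first layer $(A-I)y_1$. Now conjugate by $\Aut(G)$ and use irreducibility.
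\end{proof}

Write $\g_\C=\fr f/\fr r$, where $\fr f$ is the free Lie algebra on $V_\C$. Let $R$ be an $L$-invariant graded complement of $[\fr f,\fr r]$ in $\fr r$. It is a minimal space of relations, with weights at most $s+1\le Q$. A word $X_{i_1}\cdots X_{i_k}$ acts on a horizontal $1$-form $\alpha=(\alpha_1,\dots,\alpha_\ell)$ by $X_{i_1}\cdots X_{i_{k-1}}\alpha_{i_k}$. In particular each $r\in\fr r$ gives an operator
\[
r(\alpha)=\sum_ir_i\alpha_i,\qquad r_i\in\mathcal U.
\]
We have $[Y,r](\alpha)=Y(r(\alpha))$, and $r\mapsto(r_i)$ is the classical Magnus embedding of $\fr r/[\fr r,\fr r]$ into $\mathcal U^\ell$. The \emph{symbol} of $r$ is $\partial_\xi r=\sum r_i(\xi)X_i\in\ker\xi$.

We call a graded $L$-submodule $R'\subset R$ \emph{initial} if $R_{<w}\subset R'\subset R_{\le w}$ for some $w$. A form $\alpha\in L^Q_{loc}$ \emph{solves} $R'$ if $r(\alpha)=0$ in distributions for all $r\in R'$.

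\begin{lem}\label{l:pull}
Let $F\in\mathcal Q$ and $r\in R_w$, and let $\alpha$ be a smooth solution of $R_{<w}$. Then
\begin{equation}\label{e:pull}
r(F^*\alpha)(x)=\big((DF(x)r)(\alpha)\big)(F(x)).
\end{equation}
Consequently $F^*$ preserves the solutions of each initial $R'$.
\end{lem}

\begin{proof}
Let $\gamma$ be a horizontal loop at $y$, and let $S_k(\gamma)\in V^{\otimes k}$ be its iterated integrals. Taylor's formula gives
\[
\int_\gamma\alpha=\sum_{1\le k\le w}S_k(\gamma)(\alpha)(y)+O\big(\mathrm{length}(\gamma)^w\diam\gamma\big).
\]
Since $\gamma$ is closed, the series $1+\sum S_k(\gamma)$ is the exponential of a series in $\fr r$. Higher powers of the latter act as zero, so the terms with $k<w$ vanish.

By linearity we may take $r\in\fr r_w$ real. Choose a horizontal polygonal loop $\gamma$ at $0$ with $S_w(\gamma)=r$ and $S_k(\gamma)=0$ for $0<k<w$. For almost every $x$,
\[
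\varepsilon^{-w}\int_{x\delta_\varepsilon\gamma}F^*\alpha=\varepsilon^{-w}\int_{F(x\delta_\varepsilon\gamma)}\alpha.
\]
As $\varepsilon\to0$, the left side tends to $r(F^*\alpha)$ in distributions. On the right, $\varepsilon^{-w}S_w(F(x\delta_\varepsilon\gamma))$ is an integral of products of $w$ right translates of $DF\in L^Q_{loc}$. It tends to $DF(x)r$ in $L^1_{loc}$, and the error term tends to zero in $L^1_{loc}$. This proves \eqref{e:pull}. The last assertion follows by mollification, as $F^*$ is continuous on $L^Q_{loc}$.
\end{proof}

Let $N_\xi(R')\subset V_\C^*=\C^\ell$ be the annihilator of $\partial_\xi R'$. Thus $e^{\xi(x_1)}a$ solves $R'$ exactly when $a\in N_\xi(R')$. The next lemma is the main use of compact support. It says that such a solution is a superposition of compactly supported ones.

\begin{lem}\label{l:cut}
Let $R'$ be initial and $\xi\ne0$. Then $N_\xi(R')$ is spanned by the vectors $\kappa(\xi)$, where $\kappa\in\mathcal U^\ell$ is homogeneous and $\sum r_i\kappa_i=0$ for all $r\in R'$.
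\end{lem}

\begin{proof}
Put $\chi(x)=e^{\xi(x_1)}$. Choose connected normal subgroups $\{0\}=G_0\subset\dots\subset G_n=G$ such that $G_{k+1}/G_k$ is a central line in $G/G_k$. Let $\mathcal S_k$ be the space of solutions $\beta$ of $R'$ with $\tau_z^*\beta=\chi(z)\beta$ for $z\in G_k$. Let $\mathcal S_k^0\subset\mathcal S_k$ consist of the forms $\int_{G_k}\chi(z)^{-1}\tau_z^*\beta\,dz$, where $\beta$ is a compactly supported solution. Both spaces are invariant under left translations.

Take $F_m$ and $y_m$ from Lemma \ref{l:L}(iv). We claim that for each $k$ there are an integer $N$, a neighbourhood $O$ of the origin in $G/G_k$, a compact set $C\supset O$ and, for large $m$, linear maps $E\colon\mathcal S_k\to\mathcal S_k^0$ such that:
\begin{itemize}
\item $E\beta$ is supported over $C$;
\item $E\beta=T\beta$ over $O$, where $T=(\tau_{y_m}^*-1)^N$;
\item $E$ enlarges supports by a distance that tends to zero as $m\to\infty$.
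\end{itemize}
For $k=0$ take $E=F_m^*-1$.

Assume the claim for $k$. Choose $z\in G_{k+1}\setminus G_k$ so small that the sets $z^\nu O$, $\nu\in\mathbb Z$, cover a uniform neighbourhood of the line $G_{k+1}/G_k$. Choose $M$ so that the sets $z^{M\nu}C$ are disjoint. For $1\le i\le M$ let $E_i$ be the sum of the conjugates of $E$ by $z^\nu$, over $\nu\equiv i\pmod M$. Translation by $z$ commutes with $T$ on $\mathcal S_k$. So $(T-E_i)\beta$ vanishes over the corresponding sets $z^\nu O$, whatever $\beta$ is. For large $m$ the product $(T-E_1)\cdots(T-E_M)$ therefore vanishes over a fixed tube around the line. Hence
\[
E'=T^M-(T-E_1)\cdots(T-E_M)=\sum_iT^{i-1}E_i(T-E_{i+1})\cdots(T-E_M)
\]
equals $T^M$ over that tube. For $\beta\in\mathcal S_{k+1}$, the last expression shows that $E'\beta=\sum_\nu\chi(z^{M\nu})^{-1}\tau_{z^{M\nu}}^*\beta'$ with $\beta'\in\mathcal S_k^0$. Average $\chi(y)^{-1}\tau_y^*E'\beta$ over $y$ in the circle $G_{k+1}/\langle G_k,z^M\rangle$. This defines the required operator for $k+1$, with $NM$ in place of $N$.

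For $k=n$ the operator $E$ is the nonzero scalar $(\chi(y_m)-1)^N$, so $\mathcal S_n=\mathcal S_n^0$. Thus each $a\in N_\xi(R')$ equals $\int\chi^{-1}\beta$ for a compactly supported solution $\beta$. The homogeneous terms of $\hat\beta$ satisfy the equations in the statement, and we conclude by \eqref{e:fourier}.
\end{proof}

The dimension of $N_\xi(R')$ is always upper semicontinuous in $\xi$, and by Lemma \ref{l:cut} it is also lower semicontinuous. So $\dim\partial_\xi R'$ does not depend on $\xi\ne0$. We call it the \emph{rank} of $R'$. The module $R$ has rank $\ell-1$, because $\ad_X^sY\in\fr r$ for all $X,Y\in V_\C$.

\begin{lem}\label{l:rank}
A nonzero initial module has positive rank. If $R'\subset R''$ are initial and have the same rank, then $[V,R'']\subset(R')+[\fr r,\fr r]$, where $(R')$ is the ideal generated by $R'$.
\end{lem}

\begin{proof}
Column vectors over $\mathcal U$ that are independent at some $\xi$ are right independent over $\mathcal U$. Indeed, divide a linear relation by the largest possible power of a homogeneous central element of $[\g,\g]$, and reduce modulo that element. Repeating this gives a nontrivial relation over the polynomials in $\xi$.

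Apply this to the columns of the matrix $(r_i)_{r\in R'}$ and to the vectors $\kappa$ of Lemma \ref{l:cut}. It shows that the kernel of this matrix over the skew field of $\mathcal U$ has dimension $\dim N_\xi(R')$. The first assertion follows. It also follows that $R'$ and $R''$ have the same solutions in $\mathcal U^\ell$, and hence the same compactly supported solutions.

Let $\alpha$ be a polynomial solution of $R'$ and let $r\in R''$. Then $r(F^*\alpha-\alpha)=0$ for $F\in\mathcal Q$. So the polynomial $r(\alpha)$ is invariant under the translations in Lemma \ref{l:L}(iv) and their dilates. These generate a dense subgroup, so $r(\alpha)$ is constant. Thus $[Y,r](\alpha)=0$ for all $Y\in V$ and all such $\alpha$. By graded duality, the row of $[Y,r]$ lies in the left $\mathcal U$-module generated by the rows of $R'$. The Magnus embedding finishes the proof.
\end{proof}

\begin{prop}\label{p:pres}
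There is an irreducible $L$-module $S\subset R$, of some weight $j+1\ge2$, for which one of the following holds.
\begin{enumerate}
\item[(I)] $S$ is initial of rank $\ell-1$. We then put $\tilde\g=\fr f/(S)$.
\item[(II)] $\ell\ge4$, there is a nondegenerate bivector $Z\in R_2$ spanning an $L$-invariant line, and $\C Z\oplus S$ is initial of rank $\ell-1$. We then put $\tilde\g=\fr f/(Z,S)$.
\end{enumerate}
In either case $\tilde\g$ is finite-dimensional, and the kernel of $\tilde\g\to\g_\C$ is central and has weights at least $j+1$.
\end{prop}

\begin{proof}
Order the irreducible summands $R^1,R^2,\dots$ of $R$ by increasing weight. If $R'$ is initial with rank strictly between $0$ and $\ell-1$, then $\C\xi\mapsto N_\xi(R')\supset\C\xi$ is an algebraic nesting map of Grassmannians. By a theorem of De Concini and Reichstein \cite{DCR}, such a map sends a line to its orthogonal hyperplane for a nondegenerate alternating form. So the rank is one, $\ell\ge4$, and $\partial_\xi R'$ is spanned by $v(\xi)=\partial_\xi Z$ for a nondegenerate $Z\in\fr f_2$.

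If $R^1$ has rank $\ell-1$, we are in case (I). Suppose it has rank one. For $r\in R^1$ write $\partial_\xi r=p_r(\xi)v(\xi)$; the polynomials $p_r$ have no common zero besides $0$. We claim that $R^1$ has weight two, so that $R^1=\C Z$.

If not, there are no quadratic relations. Choose a $2$-form $\zeta$ with $\zeta(Z)\ne0$. Then $\mathcal U$ maps to the algebra defined by $[X,Y]=\zeta(X,Y)\hbar$ with $\hbar$ central. We realize the latter as the polynomials in $\xi$ and $\hbar$ with the Moyal product $PP'+\frac\hbar2\{P,P'\}+\cdots$. The row of $r$ becomes $p_rv+\hbar r'+\cdots$, and a vector $\kappa$ from Lemma \ref{l:cut} becomes $\kappa^0+\hbar\kappa'+\cdots$. The terms of order $0$ and $1$ in $\sum r_i\kappa_i=0$ give $\langle v,\kappa^0\rangle=0$ and
\[
\big\langle r'-\tfrac12\{p_r,v\},\kappa^0\big\rangle=-p_r\Big(\langle v,\kappa'\rangle+\tfrac12\sum_i\{v_i,\kappa^0_i\}\Big).
\]
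Hence $c(\xi,a)=\langle r'-\frac12\{p_r,v\},a\rangle/p_r$ is independent of $r$ for $a\in N_\xi(R^1)$. For fixed $a\neq0$ it is holomorphic and homogeneous of degree $-1$ on the punctured hyperplane $\{\xi\ne0:Z(\xi,a)=0\}$. So it vanishes. But for $\kappa=(X_1,\dots,X_\ell)$ the displayed identity shows that $c(\xi,\xi)$ is a nonzero multiple of $\zeta(Z)$. This proves the claim.

If $R^1\oplus R^2$ also had rank one, then Lemma \ref{l:rank} and a comparison of weights would make $R^2$ central in $\fr f/(Z)$. This algebra has no centre. Indeed, in a symplectic basis $X_i,Y_i$, the words avoiding $X_1Y_1$ form a basis of its enveloping algebra, and the leading word of a central element would commute with both $X_2$ and $Y_2$. So we are in case (II) with $S=R^2$.

Finally let $\fr k$ be the kernel of $\tilde\g\to\g_\C$. Lemma \ref{l:rank} with $R''=R$ gives $[\tilde\g,\fr k]\subset[\fr k,\fr k]\subset[\tilde\g,[\tilde\g,\fr k]]$. Because of the grading, $\fr k$ is central. It is then spanned by the remaining summands of $R$.
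\end{proof}

\subsection{The remaining Lie algebras}
Let $L^0$ be the identity component of $L$. By Lemma \ref{l:L}(iii) it does not consist of scalars. Fix a maximal torus and a Borel subgroup, with lowering operators $f_\alpha\in\fr n^-$ for the simple roots $\alpha$. We restrict weights to the traceless part of the Cartan subalgebra, and use an inner product invariant under its normalizer in $L$. By Clifford's theorem, the highest weights of the $L^0$-summands of an irreducible $L$-module are conjugate under automorphisms preserving the positive roots. So they have the same multiplicity, the same length, and the same \emph{height}, meaning the value on the sum of the positive coroots.

\begin{lem}\label{l:serre}
One of the following holds.
\begin{enumerate}
\item[(a)] $L^0$ is irreducible on $V_\C$, with highest weight $\mu$ and highest vector $X$. The module $S$ is generated over $L^0$ by the elements $\ad_X^j(f_\alpha X)$ with $(\mu,\alpha)>0$, and these simple roots $\alpha$ are conjugate. If $j=1$, then \textup{(I)} holds.
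\item[(b)] The weights of $V_\C$ have multiplicity one. They are the vertices of a simplex in case \textup{(I)} and of a cross-polytope in case \textup{(II)}. Each $L^0$-summand is a line, or a plane with two opposite weights. The module $S$ is generated over $L^0$ by the elements $\ad_X^jY$, where $X,Y$ are weight vectors at the ends of an edge.
\end{enumerate}
\end{lem}

\begin{proof}
Decompose $V_\C$ into irreducible $L^0$-modules, with highest vectors $X=Y_1,\dots,Y_p$ of weights $\mu=\mu_1,\dots,\mu_p$. Let $\xi$ be the functional with $\xi(X)=1$ that vanishes on $\fr n^-V_\C$ and on the other $Y_i$. A basis of $\ker\xi/\fr n^-\ker\xi$ is given by the $Y_i$ with $i\ne1$ and the nonzero $f_\alpha X$. We call these vectors \emph{generators}.

The map $\partial_\xi\colon S\to\ker\xi$ commutes with $\fr n^-$ and shifts weights by $-j\mu$. It is onto in case (I). In case (II) it is onto modulo $\partial_\xi Z$, a lowest vector of weight $-\mu$. Hence $j\mu+\nu$ is a highest weight of $S$ for the weight $\nu$ of each generator, with at most one exception. The exception can occur only in case (II), when $\partial_\xi Z\notin\fr n^-\ker\xi$, and then $\nu=-\mu$.

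Suppose that $\mu_i=\mu$ for some $i\ne1$. Then $(j+1)\mu$ is a highest weight of $S$. Comparing lengths, we see that any generator of weight different from $\mu$ must be the exceptional one. So all the $\mu_i$ are equal, $V_\C=\C^2\otimes\C^p$, and $Z$ is the product of an alternating and a symmetric tensor. We can choose the decomposition so that $\xi$ is isotropic in the second factor. Then $\partial_\xi Z\in\fr n^-\ker\xi$, and $f_\alpha X$ is not exceptional. This contradiction shows that the $\mu_i$ are distinct.

If $p=1$ there is no exception, since $\ell\ge4$ in case (II). The weight space of $(j+1)\mu-\alpha$ in $\fr f_{j+1}$ is spanned by $\ad_X^j(f_\alpha X)$, and $\partial_\xi S=\ker\xi$. For $j=1$ the module $S$ is itself initial. This gives (a).

If $p\ge2$, some $Y_i$ with $i\neq1$ is not exceptional, again because $\ell\ge4$ in case (II). Comparing heights, we see that any nonzero $f_\alpha X$ is exceptional. So the summands are lines, or else they are planes with weights $\pm\mu_i$, where the $2\mu_i$ are mutually orthogonal simple roots. For lines, let $X$ vary and compare lengths. We find that $(\mu_i,\mu_k)$ is the same for all $i\ne k$, opposite pairs being omitted in case (II). The weights therefore form a simplex or a cross-polytope. For an edge $[\mu,\nu]$, the weight space of $j\mu+\nu$ in $\fr f_{j+1}$ is spanned by $\ad_X^jY$. This gives (b).
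\end{proof}

Let $\fr l_\R$ be the Lie algebra of real matrices tangent to $L$. Let $H\in\fr l_\R$ be nonscalar and diagonalizable over $\R$, with largest eigenvalue $0$. We call $W=\ker H\subset V$ a \emph{real face}. The limit $\pi=\lim_{t\to\infty}e^{tH}$ retracts $\g$ onto the subalgebra $\fr w$ generated by $W$. Any matrix coefficient of the action of $\pi g|_{\fr w}$ on $H^*(\fr w)$ is thus a matrix coefficient of $g$ on $H^*(\g)$. Real faces exist, for otherwise $\Lambda$ would be conformal.

The relations in Lemma \ref{l:serre} are Serre relations \cite{Kac}. In case (a), enlarge the Cartan matrix of $L^0$ by a node $0$, with $a_{\alpha0}=-\langle\mu,\alpha^\vee\rangle$ and with $a_{0\alpha}=-j$ whenever $a_{\alpha0}\ne0$. Grade the resulting Kac--Moody algebra by the node $0$. Its negative part is generated by $V_\C$ and satisfies the relations $S$. So if $\fr f/(S)$ is finite-dimensional, the matrix has finite type, and by Kostant's theorem \cite{Ko} the algebra $\fr f/(S)$ is the corresponding parabolic nilradical. For a simplex in case (b), the same holds with the matrix whose off-diagonal entries are all $1-j$. These remarks apply to $\tilde\g$ in case (I). Since $\pi Z=0$, in both cases they also apply to $\pi\tilde\g$, with the centralizer of $H$ in place of $L^0$.

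\begin{proof}[Proof of Proposition \ref{p:none}]
\emph{The case $j\ge2$.} In a diagram of finite type, the node $0$ must now be a short end of $B_k$ or $G_2$, attached by the multiple bond. In case (b) the diagram must be $A_2$. So the algebras in question are free nilpotent of step $j$, where $j=2$, or $j=3$ and there are two generators. They inject into $\g_\C$ by Proposition \ref{p:pres}. Their third cohomology contains the module of the general linear group with highest weight $(2,2)$ if $j=2$, and $(4,2)$ if $j=3$ \cite{Ko}. Denoting by $\Delta_i$ the principal minors, we obtain the nonnegative matrix coefficient
\[
\phi=\Delta_2^2,\qquad\text{respectively}\qquad\phi=\Delta_1^2\Delta_2^2.
\]

In case (I), either $G=\mathbb H^1$, which is not rigid, or $L=GL(V_\C)$ and $\phi$ contradicts Lemma \ref{l:L}(ii).

In case (II), suppose that some real face $W$ has dimension at least two. The coefficient $\phi(\pi g|_W)$ is nonnegative and equals $1$ at $e^{tH}$, while $\det e^{tH}\to0$. This again contradicts Lemma \ref{l:L}(ii). So all real faces are lines. The polytope of restricted weights then has no proper edge, and the traceless part $\fr s$ of $\fr l_\R$ has real rank one.

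In case (b), the summands are permuted transitively by $\Lambda$. A nonzero split element of $\fr s$ then has only two eigenvalues, each of multiplicity $\ell/2\ge2$, which is impossible. In case (a), compact ideals of $\fr s$ act trivially on a real face, hence on $V$, so $\fr s$ is simple. If $\fr s\ne\fr{sl}_2(\R)$, the compact factor $M$ of a minimal parabolic subgroup is connected, so it fixes the highest vector. By the Cartan--Helgason theorem \cite{He2}, the fixed space of a maximal compact subgroup is then a line. This is impossible in a symplectic module. Hence $\fr s=\fr{sl}_2(\R)$ and $V=\mathrm{Sym}^d\R^2$ with $d\ge3$ odd.

We may take $Z$ real, since it spans $\fr r_2$. Write $gZ=\lambda(g)Z$. By \eqref{e:pull}, for $F\in\mathcal Q$ and every test form $\alpha$,
\[
0=\int Z(F^*\alpha)=\int Z(\alpha)\,\Big(\frac{\lambda(DF)}{J_F}\circ F^{-1}\Big).
\]
As $Z(\alpha)$ is an arbitrary horizontal divergence, $\lambda(DF)=J_F>0$. So $\Lambda$ lies in the image of $\R_+\times SL_2(\R)$. Let $t^{w_i}z^{m_i}$ be the eigenvalues of $\delta_t\,\mathrm{diag}(z,z^{-1})$ on $\g$. The Euler character of $H^*(\g)$ is $\prod_i(1-t^{w_i}z^{m_i})$. Its even part in $t$ is
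\[
\prod_{w_i\text{ even}}(1-t^{w_i}z^{m_i})\cdot\frac12\Big(\prod_{w_i\text{ odd}}(1-t^{w_i}z^{m_i})+\prod_{w_i\text{ odd}}(1+t^{w_i}z^{m_i})\Big).
\]
The last factor has nonnegative coefficients and contains $t^2z^{2d-2}$. So the product has positive degree in $z$, and $H^*(\g)$ contains $\mathrm{Sym}^{2m}\R^2$ for some $m>0$. The highest weight coefficient of this module is nonnegative on $\Lambda$ and has zeros on $L$, contrary to Lemma \ref{l:L}(ii).

\emph{The case $j=1$.} In case (b), a simplex makes $\g$ abelian. For a cross-polytope, with weight vectors $Y_{\pm i}$, the only brackets that can be nonzero are the $[Y_i,Y_{-i}]$. The relation $Z$ expresses each of them through the others, so they are central. Then $\ad Y_1$ has rank at most one, and $G$ is not rigid.

In case (a), $\tilde\g$ is the nilradical attached to a node of a connected Dynkin diagram. This node is not shorter than its neighbours, and the diagram automorphisms fixing it permute the neighbours transitively. So it is an end node, the middle node of some $A_n$, or the centre of $D_4$. As $G$ is rigid, $\tilde\g$ is neither abelian nor Heisenberg. In Bourbaki's numbering this leaves
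\[
(F_4,\alpha_4),\qquad(E_7,\alpha_2),\qquad(E_8,\alpha_1),\qquad(E_8,\alpha_2).
\]
These diagrams have no symmetries. So $L$ is connected, and its character lattice of weights is the root lattice of the exceptional algebra. That algebra is the Tanaka prolongation of $\tilde\g$ \cite{Ya}, so it inherits a real form in which the parabolic subalgebra is real. By the Satake diagrams \cite{He1}, the form is split, or it is $F_{4(-20)}$, or it is $E_{8(-24)}$ with the node $\alpha_1$. For $F_{4(-20)}$ the group $\Lambda$ would be conformal.

In the cases $E_7$ and $E_8$, the subdiagram $\{\alpha_1,\dots,\alpha_5\}$ of type $D_5$ contains all black nodes. It defines a real face $W$ of dimension $8$ or $10$, and $\fr w=W$ is abelian. So $\phi(g)=\det(\pi g|_W)$ is a matrix coefficient of $H^*(\g)$. On the centralizer of $H$ it is the character $8\epsilon_1$ or $4(\epsilon_1+\dots+\epsilon_5)$, in the usual coordinates of $D_5$. This is twice an element of the root lattice, so it is the square of a real character. Hence $\phi\ge0$ on the real points of the open Bruhat cell defined by $H$, and by density on $\Lambda$. Since $\phi(e^{tH})=1$, this contradicts Lemma \ref{l:L}(ii).

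In the split case $F_4$ we have $\g_\C=\tilde\g$, since the centre of $\tilde\g$ is irreducible and $\g$ is not abelian. The Weyl orbit of $\rho=\frac12(11,5,3,1)$ contains $\frac12(-1,9,7,5)$, which is dominant for the Levi factor $B_3$ in the last three coordinates. By Kostant's theorem, $H^*(\g)$ contains the module with highest weight $2(-3,1,1,1)$. This too is twice an element of the root lattice. The highest weight coefficient is therefore nonnegative on $\Lambda$. The module is not one-dimensional, so we contradict Lemma \ref{l:L}(ii) once more.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If there were a singular point, Lemma \ref{l:sep} and Proposition \ref{p:compact} would contradict Proposition \ref{p:none}. This completes the induction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:xie}]
The first statement follows from Theorems \ref{t:main} and \ref{t:rigid}. A $K$-quasiconformal affine map is, up to a dilation, bi-Lipschitz with a constant depending on $K$. The nonrigid groups are covered by Theorems \ref{t:kmx}(i) and \ref{t:ldx}.
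\end{proof}

\section{Examples showing the role of the assumptions}\label{s:ex}

The following examples are well known.

\begin{ex}[Rigidity]
Let $G$ be the Engel group, with $[X,Y]=Z$ and $[X,Z]=T$, and let $t$ be the coordinate dual to $X$. If $\varphi\colon\R\to\R$ has bounded third derivative, then
\[
F(x)=x\exp\big(\varphi''(t)Y-\varphi'(t)Z+\varphi(t)T\big)
\]
satisfies $DF\,X=X+\varphi'''(t)Y$ and $DF\,Y=Y$. It is bi-Lipschitz and need not be $C^1$. Here $\ad Y$ has rank one.
\end{ex}

\begin{ex}[Nondegeneracy]
On any Carnot group, if $X\in V$ and $\varphi\colon G\to\R$ is Lipschitz, then $x\mapsto\exp(\varphi(x)X)$ is a Lipschitz solution of the contact equations. These equations alone therefore give no smoothness.
\end{ex}

\begin{ex}[Global maps]
The quaternionic Heisenberg groups are rigid, and they carry conformal inversions defined away from the origin. So the maps in Theorem \ref{t:main} need not be affine. The groups $\R^n$ and $\mathbb H^n$ have global maps that are not quasi-isometries \cite{FLNOP}, so they must be excluded in Corollaries \ref{c:xie} and \ref{c:lie}.
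\end{ex}

\section{Application to sub-Riemannian Lie groups}\label{s:app}

A \emph{geodesic Lie group} is a connected Lie group with a left-invariant geodesic distance that induces its topology. This includes all Riemannian and sub-Riemannian Lie groups. We use the following result.

\begin{thm}[{\cite{FLNOP}}]\label{t:qs}
A quasiconformal homeomorphism between geodesic Lie groups of dimension greater than one is quasisymmetric.
\end{thm}

\begin{proof}[Proof of Corollary \ref{c:lie}]
Let $f\colon X\to Y$ be quasiconformal and not a quasi-isometry. The groups are then noncompact. In dimension one both are $\R$, so by Theorem \ref{t:qs} we may assume that $f$ is quasisymmetric.

Suppose that the images of unit balls under $f$ and under $f^{-1}$ had diameters bounded from below. By quasisymmetry they would contain balls of a fixed radius, and $f$ would be a quasi-isometry. We may thus assume that $\diam f(B(x_i,1))\to0$ for some points $x_i$. Translate $x_i$ and $f(x_i)$ to the identity elements and rescale $Y$. In the limit we obtain a quasisymmetric homeomorphism $h$ from $X$ onto the tangent cone $G$ of $Y$, which is a Carnot group \cite{Mi}.

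Assume that $G$ is neither $\R^n$ nor $\mathbb H^n$. The maps $h\tau_xh^{-1}$, $x\in X$, are uniformly quasisymmetric. By Corollary \ref{c:xie} they are uniformly bi-Lipschitz up to dilations. The dilation factors are bounded above and below, because $h(B(e,R))$ and $h(B(x,R))$ have comparable diameters for large $R$. Hence $\diam h(B(x,1))$ is bounded above and below, and $h$ is a quasi-isometry. The same argument applies to $h\circ f^{-1}\colon Y\to G$. So $f$ is a quasi-isometry, a contradiction.

Thus $G$ is $\R^n$ or $\mathbb H^n$, which proves the second assertion. Being quasisymmetric to $G$, the group $X$ is doubling, so it has polynomial growth. It is therefore quasi-isometric to a simply connected nilpotent Lie group $N$ \cite{Br}. Blowing down $h$, we see that the asymptotic cone of $N$ is quasisymmetric to $G$. By Pansu's theorems \cite{Pa83,Pa89}, the graded group associated with $N$ is isomorphic to $G$. It has step at most two, so $N\cong G$. The same holds for $Y$, and hence $X$ and $Y$ are quasi-isometric.
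\end{proof}

\end{document}
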